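# Adversarial Bandit Convex Optimization with Regret $\tilde O(d^{3/2}\sqrt n)$ Using a Restarted Robbins-Monro Search

Claude

*Autonomous unpublished manuscript*

**Abstract**

We give an algorithm for adversarial bandit convex optimization whose regret after $n$ rounds in $d$ dimensions is, with high probability, at most $d^{3/2}\sqrt n$ times a polylogarithmic factor. The bound holds for every convex body, for all bounded convex losses and against adaptive adversaries, and the algorithm runs in polynomial time. The best earlier bounds known to us, with or without a limit on computation, are of order $d^{5/2}\sqrt n$. The algorithm is a Robbins-Monro search for the mean and precision of a normal distribution. Its steplength constants come from properties of the normal kernel that do not depend on the losses, and it is restarted by a simple test under which restarts add nothing to the regret bound. Applications to noisy minimization, saddle point problems and submodular costs are given.

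*Some keywords*: Bandit convex optimization; online Newton step; regret; restarts; Robbins-Monro.

## 1 Introduction

Many sequential problems require a learner to choose a point, observe the loss at that point alone, and choose again. When the losses are convex functions on a convex set in $\mathbb R^d$, the problem is known as bandit convex optimization (Kleinberg, 2005; Flaxman et al., 2005). Performance over $n$ rounds is measured by the regret, the amount by which the total loss exceeds that of the best fixed point. In the *stochastic* version the loss function is fixed and is observed with noise. In the *adversarial* version it may change arbitrarily between rounds, so a region that has long looked poor may still contain the best point.

Regret of order $\sqrt n$ is attainable in both versions, and the main question is its dependence on $d$. (We omit logarithmic factors when quoting rates.) Dani et al. (2008) showed that $d\sqrt n$ is unavoidable even for linear losses. For the unconstrained stochastic problem, Lattimore and György (2023) obtained $d^{3/2}\sqrt n$, and Fokkema et al. (2024) extended this to constrained problems, up to a factor that depends on the constraint set. For the adversarial problem, Bubeck and Eldan (2016) proved the first bound polynomial in $d$, and Bubeck et al. (2017) gave a polynomial-time algorithm with regret $d^{10.5}\sqrt n$. Lattimore (2020) obtained $d^{5/2}\sqrt n$ by a non-constructive argument. Fokkema et al. (2024) gave an efficient algorithm with regret $d^{7/2}\sqrt n$, sharpened to $d^{5/2}\sqrt n$ in the monograph of Lattimore (2024). To our knowledge no smaller exponent has been proved, and it has remained open whether the adversarial problem admits the stochastic rate.

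In this article we show that it does, with a polynomial-time algorithm. Our algorithm resembles the method of Garthwaite et al. (2010) for tuning a Metropolis-Hastings sampler. The steplength of their Robbins-Monro search should depend on a slope that is very hard to estimate. They differentiate the normal proposal density with respect to its scale, and obtain relations for that slope which involve the dimension and hardly involve the target. This lets them fix the steplength in advance as a multiple of the current scale. They then monitor the search and restart it when it has moved too far. We use the same differentiation in (2), with a convex loss in place of the acceptance probability.

The closest earlier algorithm is that of Fokkema et al. (2024), from which we take the Newton-type update and the extension of a loss beyond its domain. The Gaussian lower approximation in Proposition 1 is a variant of one used by Lattimore and György (2023), which derives from Bubeck et al. (2017). Shrinking regions of validity, and restarts when the regret is negative, appear in Hazan and Li (2016), Bubeck et al. (2017) and Suggala et al. (2021). To force the regret to be negative, Bubeck et al. raise the learning rate and Fokkema et al. add bonus terms. These corrections may be needed about $d$ times, so each can have relative size only about $1/d$. Our new ingredient is a restart test that needs no corrections. The search uses only half of the curvature to which it is entitled, and the unused half pays for the restart.

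Section 2 describes the problem and the Robbins-Monro framework. Section 3 gives the results that determine the steplength constants. Section 4 contains the algorithm and the main result, Proposition 5. Applications are given in Section 5, and Section 6 discusses what remains open.

## 2 The Robbins-Monro process with bandit feedback

Let $K\subset\mathbb R^d$ be a known convex body. In round $t=1,\dots,n$ an adversary, who may use everything that happened in earlier rounds, chooses a convex function $f_t:K\to[0,1]$. Without seeing it, the learner chooses a random $A_t\in K$ and observes $y_t\in[0,1]$. Given the past, $f_t$ and the learner's random draw, $y_t$ has mean $f_t(A_t)$. Exact feedback, $y_t=f_t(A_t)$, is a special case. The regret is

$$R_n=\sup_{x\in K}\sum_{t=1}^n\{f_t(A_t)-f_t(x)\}.$$

The process of Robbins and Monro (1951) moves a parameter by a multiple of a noisy observation. Here the parameters are the mean $\mu$ and precision matrix $P$ of a normal vector $X=\mu+P^{-1/2}Z$, where $Z\sim N(0,I)$. We write $\|u\|_S^2=u'Su$ for any symmetric matrix $S$, $|u|$ for the Euclidean norm, and $\|S\|$ for the operator norm.

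Let $h$ be convex and Lipschitz on $\mathbb R^d$. Differentiating the normal density shows that the gradient and Hessian of $Eh(X)$ with respect to $\mu$ are

$$g=E\{h(X)P^{1/2}Z\},\qquad H=E\{h(X)P^{1/2}(ZZ'-I)P^{1/2}\}.\tag{1}$$

Both can be estimated from one observation, and $H\succeq0$ by convexity. Differentiating with respect to the scale, as Garthwaite et al. (2010) do for the acceptance rate, gives

$$\frac{d}{d\sigma}Eh(\mu+\sigma P^{-1/2}Z)\Big|_{\sigma=1}=E\{h(X)(|Z|^2-d)\}=\operatorname{tr}(HP^{-1}).\tag{2}$$

If $h$ is $\Lambda$-Lipschitz, then $g=E\nabla h(X)$ and $H=E\{\nabla h(X)Z'\}P^{1/2}$, so

$$|g|\le\Lambda,\qquad u'Hu\le\Lambda|u|\,\|u\|_P .\tag{3}$$

The search will change $\mu$ in proportion to an estimate of $g$, and $P$ in proportion to an estimate of $H$. The two steplength constants should reflect the distance over which $g$ and $H$ remain informative about $h$. That distance cannot usefully be estimated when $h$ changes in every round. In the next section we bound it using the kernel alone.

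## 3 Choice of the steplength constants

Fix a failure probability $\delta\in(0,1)$ and put $L=c_0\log(2n/\delta)$. Define

$$U=dL^3,\quad \lambda=\frac1{UL},\quad a=L\sqrt{\frac dn},\quad b=\frac{a\lambda}4,\quad \varepsilon=\frac{d^{3/2}L^5}{\sqrt n},\quad B=\frac{U^2}L .\tag{4}$$

The steplength constants are $a$ and $b$. The quantity $B$ is the unit in which errors are measured, and $B/a=n\varepsilon/L$.

Throughout, $C$ denotes absolute constants that do not depend on $c_0$. We take $c_0$ to be a large absolute constant, so that $C/\sqrt L$ is as small as required and $n^Ce^{-L/C}\le\delta/n$ for each $C$ that occurs. Our bound will be $R_n\le2n\varepsilon$, which is trivial if $\varepsilon>1/2$. We therefore assume $\varepsilon\le1/2$, so that $d$, $U$ and $1/\varepsilon$ are at most $\sqrt n$.

**Proposition 1.** *Let $h$ be convex on $\mathbb R^d$ and $n$-Lipschitz with respect to $\|\cdot\|_P$. Define*

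$$s(x)=\frac1\lambda\left[Eh\{X+\lambda(x-\mu)\}-(1-\lambda)Eh\Big(\mu+\frac{X-\mu}{1-\lambda}\Big)\right].$$

*Then $s$ is convex, $s\le h$ everywhere, and*

$$Eh(X)\le s(\mu)+3\operatorname{tr}(HP^{-1})+1/n.\tag{5}$$

*Moreover, whenever $\|x-\mu\|_P\le2U$,*

$$\frac\lambda4\|x-\mu\|_H^2-\frac1n\le s(x)-s(\mu)-g'(x-\mu)\le\lambda\|x-\mu\|_H^2+\frac1n.\tag{6}$$

**Proof:** After an affine change of variables, $\mu=0$ and $P=I$. Convexity of $s$ is clear. Applying convexity of $h$ to $\lambda x+(1-\lambda)\{Z/(1-\lambda)\}$ gives $s\le h$.

Let $F(\sigma)=Eh(\sigma Z)$, which is convex, and let $\sigma_1=1/(1-\lambda)$. Then

$$Eh(Z)-s(0)=\frac{F(\sigma_1)-F(1)}{\sigma_1-1}\le F'(\sigma_1).$$

Let $\psi(r)$ be the mean of $h(r\theta)$ for $\theta$ uniform on the unit sphere. It is even and convex, so $0\le\psi'\le n$ on $(0,\infty)$. If $\varphi_\sigma$ is the $N(0,\sigma^2I)$ density, then

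$$\sigma F'(\sigma)=\int|z|\,\psi'(|z|)\,\varphi_\sigma(z)\,dz .$$

Now $\varphi_{\sigma_1}(z)/\varphi_1(z)\le e^{\lambda|z|^2}\le3$ when $|z|^2\le1/\lambda=dL^4$. At $\sigma=\sigma_1$ the other values of $z$ contribute at most $2n\sqrt d\,e^{-L/C}\le1/n$. Hence $F'(\sigma_1)\le3F'(1)+1/n$, and (5) follows from (2).

For (6), write $x=\rho u$ with $|u|=1$ and $0\le\rho\le2U$, and put $k(w)=Eh(wu+Z)$. Then $k$ is the convolution of the univariate normal density $\varphi$ with a convex $n$-Lipschitz function. Thus $k''(w)=\int\varphi(r-w)\,\nu(dr)$ for a positive measure $\nu$ of mass at most $2n$.

Let $0\le w\le\lambda\rho\le2/L$. If $|r|\le L/4$, then $\varphi(r-w)/\varphi(r)$ lies in $[1/2,2]$. Otherwise both densities are below $e^{-L}$. Therefore

$$\tfrac12k''(0)-2ne^{-L}\le k''(w)\le2k''(0)+2ne^{-L}.$$

Finally, $s(x)-s(0)=\{k(\lambda\rho)-k(0)\}/\lambda$, while $\rho k'(0)=g'x$ and $\rho^2k''(0)=x'Hx$. Taylor's theorem gives (6). $\Box$

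Thus, whatever the loss, a quadratic describes $s$ over about $d$ standard deviations, and its curvature is about $H/d$. This fixes the ratio $b/a$.

Two further results are needed, because a normal vector need not lie in $K$. The first supplies the starting distribution. When $0$ is interior to $K$, write $\pi(x)=\inf\{r>0:x\in rK\}$ for the gauge of $K$.

**Proposition 2.** *There is an affine change of coordinates after which $0$ is interior to $K$, $E\pi(Z)\le2$, and $|x|\le640\,d\sqrt{\log(2d)}$ for all $x\in K$.*

**Proof:** In the appendix.

We use these coordinates from now on, so $|x|^2\le B$ on $K$. For a unit vector $u$, Jensen's inequality gives $E\pi(Z)\ge E\pi\{(u'Z)u\}\ge\pi(u)/3$. Hence $\pi$ is 6-Lipschitz. Define

$$r(x)=\max\{1,\pi(x)\},\qquad p(x)=\frac{r(x)-1}\varepsilon,\qquad A(x)=\frac{(1-\varepsilon)x}{r(x)}\in K .$$

**Proposition 3.** *Let $f:K\to[0,1]$ be convex and put $h(x)=r(x)f\{A(x)\}+2p(x)$. Then $h$ is convex and $(18/\varepsilon)$-Lipschitz on $\mathbb R^d$, $h\le f+\varepsilon$ on $K$, and*

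$$f\{A(x)\}+2p(x)\le h(x)\le1+3p(x).\tag{7}$$

**Proof:** The function $k(x,r)=rf\{(1-\varepsilon)x/r\}$ is jointly convex on the set where $r>0$ and $r\ge(1-\varepsilon)\pi(x)$, and there $0\le k\le r$. If $r\ge\pi(x)$, the chord of $k(x,\cdot)$ from $(1-\varepsilon)r$ to $r$ has slope at least $-1/\varepsilon$. Hence $k(x,r)+(r-1)/\varepsilon$ is non-decreasing in $r$ for $r\ge\pi(x)$. Substituting the convex function $r(x)$ therefore gives a convex function, and adding $p$ gives $h$.

Inequality (7) is immediate. It implies $h(x)\le1+18|x|/\varepsilon$, which for a convex function gives the Lipschitz bound. On $K$, we have $h(x)=f\{(1-\varepsilon)x\}\le f(x)+\varepsilon$. $\Box$

We write $h_t$ for the extension of $f_t$.

## 4 A search algorithm with restarts

The $n$ rounds are divided into consecutive searches. We first describe one search, numbering its rounds $t=1,\dots,T$, and then give the rule that ends it.

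### 4.1 Steps of a search

A search starts with $\mu_1=0$, $P_1=I$, $\ell_0(x)=0$ and $\Gamma_0(x)=|x|^2$. Round $t$ has three steps.

1. Draw $Z_t\sim N(0,I)$, put $X_t=\mu_t+P_t^{-1/2}Z_t$, play $A_t=A(X_t)$ and observe $y_t$.

2. Let $G_t$ be the event that $r(X_t)\le1+\sqrt L$ and $|Z_t|^2\le dL$. Put $Y_t=r(X_t)y_t+2p(X_t)$ on $G_t$, and $Y_t=0$ otherwise. Following (1), set
$$\hat g_t=Y_tP_t^{1/2}Z_t,\qquad \hat H_t=Y_tP_t^{1/2}(Z_tZ_t'-I)P_t^{1/2}.$$

3. Set
$$\ell_t(x)=\ell_{t-1}(x)+a\hat g_t'(x-\mu_t),\qquad \Gamma_t(x)=\Gamma_{t-1}(x)+b\|x-\mu_t\|^2_{\hat H_t},$$
$$Q_t=\ell_t+\tfrac12\Gamma_t,\qquad P_{t+1}=P_t+b\hat H_t,\qquad \mu_{t+1}=\arg\min_{x\in K}Q_t(x).$$

The Hessian of $Q_t$ is $P_{t+1}$. While the constraint is inactive, step 3 is the Robbins-Monro step $\mu_{t+1}=\mu_t-aP_{t+1}^{-1}\hat g_t$.

Put $M=4\sqrt L/\varepsilon$. Then $0\le Y_t\le M$, $aM=4/(dL^{7/2})$ and $M^2L\le n$. It follows that

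$$-\tfrac12P_t\preceq b\hat H_t\preceq\tfrac12P_t,\tag{8}$$

so $P_t$ is always positive definite.

Each round needs one evaluation of $\pi$, one convex quadratic program over $K$, and one matrix square root. These are polynomial-time operations given a membership oracle for $K$ with known inner and outer balls (Grötschel et al., 1988). So is the preliminary change of coordinates, as the appendix shows. We assume exact arithmetic.

### 4.2 Monitoring and restarting

A search ends after round $t$ if

$$\Gamma_t(\mu_{t+1})>U^2/100\qquad\text{or}\qquad\sum_{j\le t}Y_j^2>3n.\tag{9}$$

A new search then begins from the initial values, with the same constants. The last search ends when the $n$ rounds are exhausted.

The first test is the essential one. It detects that the mean has moved far from the places where curvature was recorded, with distance measured by that curvature. The second test guards against frequent sampling outside $K$.

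By (9), every search has $\sum Y_t^2\le3n+M^2\le4n$. Since $\mu_t$ minimizes $Q_{t-1}$ over $K$, for $x\in K$ we have

$$Q_t(x)\ge Q_{t-1}(\mu_t)+a\hat g_t'(x-\mu_t)+\tfrac12\|x-\mu_t\|^2_{P_{t+1}}.$$

Also $Q_t(\mu_{t+1})\le Q_t(\mu_t)=Q_{t-1}(\mu_t)$, and $\hat g_t'P_{t+1}^{-1}\hat g_t\le2dLY_t^2$ by (8). So the minimum over $K$ never rises, and in round $t$ it falls by at most $a^2dLY_t^2$. The step $\mu_{t+1}-\mu_t$ has $P_{t+1}$-norm at most $2aM\sqrt{2dL}$. As $4a^2dLn\le B$, we obtain

$$-B\le Q_t(\mu_{t+1})\le0,\qquad\|\mu_{t+1}-\mu_t\|_{P_{t+1}}\le1.\tag{10}$$

### 4.3 The regret bound

Let $g_t$, $H_t$ and $s_t$ be the quantities of (1) and Proposition 1 for $h_t$, $\mu_t$ and $P_t$. Define noise-free versions of the statistics by

$$\bar\ell_t(x)=a\sum_{j\le t}g_j'(x-\mu_j),\qquad\bar\Gamma_t(x)=|x|^2+b\sum_{j\le t}\|x-\mu_j\|^2_{H_j},\qquad\bar P_{t+1}=I+b\sum_{j\le t}H_j.$$

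Since $H_j\succeq0$, the ellipsoids $\Omega_t=\{x\in\mathbb R^d:\bar\Gamma_t(x)\le U^2\}$ decrease with $t$. Also $\bar\Gamma_t^{1/2}$ is the Euclidean norm of an affine function of $x$, so the triangle inequality gives

$$\big|\bar\Gamma_t(x)^{1/2}-\bar\Gamma_t(z)^{1/2}\big|\le\|x-z\|_{\bar P_{t+1}}\le\bar\Gamma_t(x)^{1/2}+\bar\Gamma_t(z)^{1/2}.\tag{11}$$

**Proposition 4.** *Given everything that precedes a search, the following hold with probability at least $1-\delta/n$.*

*(i) $P_t\succeq I/2$ for $t\le T$, $P_{T+1}\succeq\bar P_{T+1}/2$, and $\bar\Gamma_T(\mu_{T+1})\le U^2/49$.*

*(ii) Every $x\in\Omega_T$ satisfies $\|x-\mu_t\|_{P_t}\le2U$ for all $t\le T$, and*
$$|\ell_T(x)-\bar\ell_T(x)|+|\Gamma_T(x)-\bar\Gamma_T(x)|\le CB.$$

*(iii) $\sum_{t\le T}\{h_t(X_t)-s_t(\mu_t)\}\le CB/a$.*

**Proof:** In the appendix.

We can now prove the main result.

**Proposition 5.** *There is an absolute constant $c_0$ such that, for every convex body $K\subset\mathbb R^d$, every $n$, every $\delta\in(0,1)$ and every adversary, the algorithm satisfies*

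$$R_n\le2\,d^{3/2}\sqrt n\,\{c_0\log(2n/\delta)\}^5$$

*with probability at least $1-\delta$.*

**Proof:** There are at most $n$ searches, so with probability at least $1-\delta$ the conclusions of Proposition 4 hold for all of them. Consider one search, and put

$$S(x)=a\sum_{t\le T}\{s_t(x)-s_t(\mu_t)\},\qquad z=\mu_{T+1},\qquad\gamma=\bar\Gamma_T(z)\le U^2/49 .$$

The function $S$ is convex on $\mathbb R^d$. By (i) and Proposition 3, Proposition 1 applies in every round.

Let $x\in K\cap\Omega_T$. By (ii) we may sum (6) over $t$, which gives

$$\bar\ell_T(x)+\bar\Gamma_T(x)-|x|^2-a\le S(x)\le\bar\ell_T(x)+4\bar\Gamma_T(x)+a .$$

Now $|x|^2\le B$, and $Q_T(x)$ is within $CB$ of $\bar\ell_T(x)+\bar\Gamma_T(x)/2$. Hence

$$Q_T(x)+\tfrac12\bar\Gamma_T(x)-CB\le S(x)\le Q_T(x)+4\bar\Gamma_T(x)+CB.\tag{12}$$

The term $\bar\Gamma_T(x)/2$ on the left is the curvature that the search left unused.

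As $z$ minimizes $Q_T$ over $K$, (10) and (i) give $Q_T(x)\ge-B+\|x-z\|^2_{\bar P_{T+1}}/4$. Therefore, on $K\cap\Omega_T$,

$$S(x)\ge\tfrac14\|x-z\|^2_{\bar P_{T+1}}+\tfrac12\bar\Gamma_T(x)-CB\ge\gamma/8-CB,\tag{13}$$

where the second inequality uses (11).

Next let $x\in K\setminus\Omega_T$. The segment from $z$ to $x$ contains a point $x_1\in K$ with $\bar\Gamma_T(x_1)=U^2$. The first inequality in (13) gives $S(x_1)\ge U^2/4$. On the other hand, (10) and (12) give $S(z)\le4\gamma+CB\le U^2/10$. By convexity, $S(x)\ge S(x_1)\ge\gamma/8$. Thus $S\ge\gamma/8-CB$ on the whole of $K$.

By Propositions 1 and 3, $f_t(A_t)\le h_t(X_t)-2p(X_t)$, and $f_t(x)\ge s_t(x)-\varepsilon$ for $x\in K$. Using (iii), every $x\in K$ therefore satisfies

$$\sum_{t\le T}\{f_t(A_t)-f_t(x)\}\le T\varepsilon+\frac{CB-\gamma/8}a-2\sum_{t\le T}p(X_t).\tag{14}$$

If the search ends through the first test in (9), then $\gamma\ge U^2/100-CB$ by (ii). Since $B=U^2/L$, the right side of (14) is at most $T\varepsilon$.

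Suppose instead that it ends through the second test. On $G_t$ we have $Y_t\le1+3p(X_t)$ and $p(X_t)\le\sqrt L/\varepsilon$. So in every round $Y_t^2\le2+18p(X_t)\sqrt L/\varepsilon$. Hence

$$\sum_{t\le T}p(X_t)\ge\frac{n\varepsilon}{18\sqrt L}=\frac{\sqrt L}{18}\cdot\frac Ba,$$

and again the right side of (14) is at most $T\varepsilon$.

Only the last search can end in another way, and it contributes at most $T\varepsilon+CB/a$. Adding over searches gives $R_n\le n\varepsilon+Cn\varepsilon/L\le2n\varepsilon$. $\Box$

## 5 Examples

### 5.1 Noisy convex minimization

Suppose that $f_t=f$ for all $t$, and let $\bar A$ be the mean of the points played. Convexity gives $f(\bar A)-\inf_Kf\le R_n/n$. Hence $\tilde O(d^3/\eta^2)$ noisy evaluations give an $\eta$-optimal point with high probability. No Lipschitz condition is needed, and the bound has no factor that depends on the shape of $K$.

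### 5.2 Saddle points from noisy function values

Let $K_1$ and $K_2$ be convex bodies of dimensions $d_1$ and $d_2$, and let $\phi:K_1\times K_2\to[0,1]$ be convex in its first argument and concave in its second. Run one copy of the algorithm on each body. In round $t$ they play $A_t^{(1)}$ and $A_t^{(2)}$, and one noisy value $y_t\in[0,1]$ of $\phi(A_t^{(1)},A_t^{(2)})$ is observed. The first copy receives $y_t$ and the second receives $1-y_t$.

The two draws are independent given the past, so each copy may regard the other as an adaptive adversary who moves first. Adding the two regrets and using Jensen's inequality gives

$$\sup_w\phi(\bar A^{(1)},w)-\inf_x\phi(x,\bar A^{(2)})\le\{R_n^{(1)}+R_n^{(2)}\}/n .$$

Thus $\tilde O\{(d_1+d_2)^3/\eta^2\}$ evaluations give an $\eta$-saddle point. Here the adversarial guarantee is needed even though $\phi$ is fixed.

### 5.3 Submodular losses

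Suppose that the learner chooses a subset of $\{1,\dots,d\}$ and observes only its loss under a submodular function $F_t$ with values in $[0,1]$. Hazan and Kale (2012) obtained regret of order $dn^{2/3}$ for this problem.

For $V$ uniform on $[0,1]$, the function $f_t(x)=EF_t(\{i:x_i>V\})$ is convex on $[0,1]^d$ and agrees with $F_t$ at the vertices (Lovász, 1983). Run the algorithm on the cube, and in each round play the set obtained by thresholding $A_t$ at a fresh $V$. The observed loss is a valid $y_t$. By Proposition 5 and Azuma's inequality, the regret against the best fixed set is $\tilde O(d^{3/2}\sqrt n)$ with high probability.

## 6 Discussion

This paper brings the adversarial regret bound for convex bandits down to the rate known for stochastic losses. The exponent has a simple source. The normal kernel makes a quadratic model reliable over about $d$ standard deviations, and the errors in the estimated gradients accumulate to about $\sqrt{dn}$. The regret is the product of these quantities. The further cost of an adversary in earlier analyses is avoided, because a large movement of the mean already shows that the search has gained on every competitor.

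We have not determined the minimax dependence on $d$, and we make no claim that the exponent $3/2$ is optimal. Bakhtiari et al. (2025) show that the standard information-theoretic analysis cannot improve on it. The constant $c_0$ and the power of the logarithm were chosen to keep the proofs short, and the values in (4) are not intended for practical use.

## Appendix: Proofs of Propositions 2 and 4

We use two standard inequalities. First, a $\Lambda$-Lipschitz function of $Z$ exceeds its mean by $\Lambda u$ with probability at most $e^{-u^2/2}$. Second, let a martingale start at zero and have increments bounded by $\beta$. For $V,k>0$, the probability that at some time it exceeds $2\sqrt{Vk}+4\beta k$, while its conditional variances so far sum to at most $V$, is at most $e^{-k}$ (Freedman, 1975).

**Proof of Proposition 2.** The construction is a non-symmetric form of the $\ell$-position of Figiel and Tomczak-Jaegermann (1979). By John's theorem we may assume that $K$ contains the unit ball and lies in the concentric ball of radius $2d^2$. Let $\pi_0$ be its gauge, which is 1-Lipschitz.

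Call a vector $m$ and positive definite matrix $D$ *feasible* if $E\pi_0(m+DZ)\le1/2$. The feasible pairs form a non-empty bounded set. Choose one for which $\det D$ is at least one tenth of its supremum, and put $X=m+DZ$. Jensen's inequality gives $\pi_0(m)\le1/2$, so $m$ is interior to $K$ and $2m\in K$.

Let $x\in K$ and $\rho=|D^{-1}(x-m)|$. Take a standard normal $N$ independent of $Z$, and put

$$k=2\sqrt{\log(2d)},\qquad W=m+\Big(\frac12+\frac N{2k}\Big)(x-m).$$

Then $W\in K$ when $|N|\le k$. Since $|x-m|\le4d^2$,

$$E\pi_0(W)\le1+4d^2\varphi(k)/k\le2 .$$

The normal vector $X^*=\{1-1/(2d)\}X+W/(8d)$ therefore satisfies $E\pi_0(X^*)\le1/2$, so it corresponds to a feasible pair. Its covariance matrix is

$$\Big(1-\frac1{2d}\Big)^2D^2+\frac{(x-m)(x-m)'}{(16dk)^2},$$

whose square root has determinant at least $\rho\det D/(32dk)$. Hence $\rho\le320dk$.

Let $\pi_1$ be the gauge of $K-m$ and put $r=\max\{1,\pi_0(X)\}$. Both $X/r-m$ and $m$ belong to $K-m$, and $X-m=r(X/r-m)+(r-1)m$. Thus

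$$\pi_1(DZ)\le2r-1\le1+2\pi_0(X),$$

and $E\pi_1(DZ)\le2$. The map $x\mapsto D^{-1}(x-m)$ has the required properties. $\Box$

*Computation.* The initial rounding, with ratio at most $2d^2$, takes polynomial time (Grötschel et al., 1988). The function $E\pi_0(m+DZ)$ is convex and positively homogeneous in $(m,D)$, and is at least an inverse polynomial in $d$ on the unit sphere of such pairs. Gaussian concentration and a net on that sphere show that an average over $\mathrm{poly}\{d,\log(1/\delta)\}$ draws approximates it uniformly to within a factor $1\pm1/(4d)$, with probability at least $1-\delta$. Maximize $\log\det D$ subject to this average being at most $\{1-1/(4d)\}/2$. This is a convex program, its solutions are feasible, and by homogeneity its optimal determinant is at least half the supremum. An approximate solution therefore suffices.

**Proof of Proposition 4.** Write $E_t$ for expectation given the past and $f_t$. Call round $t$ of the search *regular* if, for all $j\le t$,

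$$\tfrac12\bar P_j\preceq P_j\preceq2\bar P_j,\qquad\bar\Gamma_{j-1}(\mu_j)\le U^2/64.$$

Round 1 is regular. Whether round $t$ belongs to the search and is regular is determined before it is played. We establish estimates for regular rounds, and then show that all rounds are regular.

*Step 1: deterministic bounds.* Let $t$ be regular, so that $P_t\succeq I/2$. Apply (3) with $\Lambda=18/\varepsilon$, noting that $a/\varepsilon=1/(dL^4)$. This gives

$$0\preceq bH_t\preceq\tfrac12P_t\preceq\bar P_t,\qquad\|bH_t\|\le\tfrac12\|\bar P_t\|^{1/2}.\tag{A.1}$$

The same holds in earlier rounds, so $\|\bar P_{t+1}\|\le1+(n/2)\|\bar P_{t+1}\|^{1/2}$. Therefore

$$\|\bar P_{t+1}\|\le n^2,\qquad\|P_t\|\le2n^2.\tag{A.2}$$

If $x\in\Omega_t$ and $j\le t$, then $x\in\Omega_{j-1}$, and (11) gives

$$\|x-\mu_j\|_{P_j}\le\sqrt2\,(U+U/8)\le2U.\tag{A.3}$$

*Step 2: truncation and second moments.* Since $\mu_t\in K$, we have $r(X_t)-1\le\pi(P_t^{-1/2}Z_t)$. In a regular round $P_t^{-1}\preceq2I$. So the right side is a 9-Lipschitz function of $Z_t$, and by Jensen's inequality its mean is at most $2\sqrt2$.

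Gaussian concentration now shows that $G_t$ fails with conditional probability at most $e^{-L/C}$. It also shows that the untruncated observation $r(X_t)y_t+2p(X_t)$ has conditional $L^4$ norm at most $C/\varepsilon$. Except with probability $ne^{-L/C}$, the event $G_t$ occurs in every regular round.

As $e^{-u}\le1-u/2$ on $[0,1]$, the process $\exp\{\sum(E_tY_t^2/2-Y_t^2)/M^2\}$, with the sum taken over regular rounds, is a supermartingale. Hence, except with probability $e^{-L}$,

$$\sum_{t\text{ regular}}E_tY_t^2\le8n+2M^2L\le10n.\tag{A.4}$$

*Step 3: uniform concentration.* Take an $n^{-4}$-net of the ball $\{|x|\le U\}$, with at most $e^{dL}$ points, and fix $x$ in the net. Let $v_t=P_t^{1/2}(x-\mu_t)$ if round $t$ is regular and this vector has length at most $3U$. Otherwise let $v_t=0$. Put

$$\xi_t=aY_tv_t'Z_t,\qquad\zeta_t=bY_t\{(v_t'Z_t)^2-|v_t|^2\}.$$

When $v_t\ne0$, these are the increments of $\ell_t(x)$ and $\Gamma_t(x)$. The untruncated observation has conditional mean $h_t(X_t)$ given $X_t$. So by (1), Step 2 and Hölder's inequality, $E_t\xi_t$ and $E_t\zeta_t$ are then within $1/n$ of the increments of $\bar\ell_t(x)$ and $\bar\Gamma_t(x)$.

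Since $bU^2=aU/(4L)$, and $|Z_t|^2\le dL$ whenever $Y_t\ne0$,

$$|\xi_t|+|\zeta_t|\le CaMUd\sqrt L\le CU/L^3.$$

To bound second moments, split according to whether $(v_t'Z_t)^2\le L|v_t|^2$, and use $Y_t\le M$ on the complementary event. This gives

$$E_t\xi_t^2+E_t\zeta_t^2\le Ca^2U^2L\,(E_tY_t^2+1).$$

Under (A.4) these sum to at most $Ca^2U^2Ln$.

Apply Freedman's inequality with $k=2dL$ to both centred sums, with both signs, at every point of the net. Except with probability $4e^{-L}$, on the event (A.4) all their partial sums are bounded in absolute value by

$$C\big(aUL\sqrt{dn}+Ud/L^2\big)\le CB.$$

Now let $t$ be regular and let $x$ be any point of $\Omega_t$. Then $|x|\le U$, so some net point $x^*$ is within $n^{-4}$ of $x$. By (A.2) and (A.3), $\|x^*-\mu_j\|_{P_j}\le3U$ for all $j\le t$, so the preceding estimates apply to $x^*$ in all these rounds. By (3), (8), (A.1) and (A.2), each increment of $\ell$, $\bar\ell$, $\Gamma$ and $\bar\Gamma$ has gradient of length at most $CnU$ on the segment from $x^*$ to $x$. Moving from $x^*$ to $x$ therefore changes their sums by at most $CU/n^2$. We conclude that

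$$|\ell_t(x)-\bar\ell_t(x)|+|\Gamma_t(x)-\bar\Gamma_t(x)|\le CB\qquad\text{for all regular $t$ and all }x\in\Omega_t.\tag{A.5}$$

*Step 4: every round is regular.* Suppose that (A.5) holds and $t$ is regular. Then $\bar\Gamma_t(\mu_t)=\bar\Gamma_{t-1}(\mu_t)\le U^2/64$. By (11), the points $\mu_t\pm u$ lie in $\Omega_t$ whenever $\|u\|_{\bar P_{t+1}}=U/2$.

The second difference of $\Gamma_t-\bar\Gamma_t$ at $\mu_t-u$, $\mu_t$, $\mu_t+u$ equals $2u'(P_{t+1}-\bar P_{t+1})u$. Hence

$$|u'(P_{t+1}-\bar P_{t+1})u|\le CB\le U^2/8,$$

which gives $\bar P_{t+1}/2\preceq P_{t+1}\preceq2\bar P_{t+1}$. By (10) and (11),

$$\bar\Gamma_t(\mu_{t+1})^{1/2}\le U/8+\sqrt2\le U/7 .$$

In particular $\mu_{t+1}\in\Omega_t$. If the search continues, then (9) and (A.5) give $\bar\Gamma_t(\mu_{t+1})\le U^2/100+CB\le U^2/64$, so round $t+1$ is regular.

By induction all $T$ rounds are regular. The displays of this step, with $t=T$, give (i). Inequalities (A.3) and (A.5) give (ii).

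*Step 5: the cost of sampling.* The variable $h_t(X_t)1_{G_t}$ is the conditional mean of $Y_t$ given the past, $f_t$ and $X_t$. It lies in $[0,M]$, its conditional mean is at most $E_th_t(X_t)$, and its conditional second moment is at most $E_tY_t^2$. Apply Freedman's inequality over the regular rounds with $k=L$. Outside a further event of probability $e^{-L}$, Steps 2 and 4 then give

$$\sum_{t\le T}\{h_t(X_t)-E_th_t(X_t)\}\le C(\sqrt{nL}+ML)\le B/a.$$

Next, $u\le2\log(1+u)$ on $[0,1]$, so (A.1) implies

$$b\operatorname{tr}(H_tP_t^{-1})\le2b\operatorname{tr}(H_t\bar P_t^{-1})\le4\log\frac{\det\bar P_{t+1}}{\det\bar P_t}.$$

Summing and using (A.2),

$$\sum_{t\le T}\operatorname{tr}(H_tP_t^{-1})\le\frac{8d\log n}b\le\frac{dL}b=\frac{4B}a .$$

Together with (5), these bounds give (iii). The excluded events have total probability at most $ne^{-L/C}+6e^{-L}\le\delta/n$. $\Box$
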